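\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\mm}{\mathsf m}
\newcommand{\ee}{\mathsf e}
\newcommand{\pp}{\mathsf p}
\newcommand{\dd}{\mathsf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
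\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Partially rectangular billiards]
{Optimal nonconcentration and bouncing ball modes in partially
rectangular billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normalized eigenfunction of energy $E$ in a partially
rectangular billiard has norm at least $cE^{-\rho}$ outside the rectangle.
Here $\rho=\min(\frac38,\frac3{2\gamma+4})$, and the wing meets the
rectangle with contact of order at least $\gamma\ge1$. No non-resonance
condition is needed, and for every $\gamma$ the exponent is optimal in this
class of billiards. For the Bunimovich stadium we get $\rho=\frac38$. We
also prove that almost every Bunimovich stadium has bouncing ball modes,
whose norm in the wings is $O(E^{-1/8}\log E)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about how small an eigenfunction of a stadium-like billiard
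can be outside the rectangular part. In an ergodic billiard, a density one
sequence of eigenfunctions equidistributes \cite{GL,ZZ}. The Bunimovich
stadium has long been expected to carry exceptional eigenfunctions as well,
the bouncing ball modes, which resemble eigenfunctions of the rectangle
\cite{BSS,LBK}. Hassell \cite{Has} proved that quantum unique ergodicity
fails for almost every stadium (see also \cite{LL}). Recently Li and Zworski
\cite{LZ} proved that, for almost every horizontal stretching of a stadium,
some sequence of eigenfunctions concentrates in the rectangle. Their
argument varies the eccentricity of the wings, so it does not cover circular
wings. It gives neither a rate nor convergence to a mode of the rectangle.

In the other direction, Burq and Zworski \cite{BZ} showed that eigenfunctions
have mass in every neighbourhood of the wings $W$. For $W$ itself, one looks
for an estimate
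\begin{equation}\label{eq:goal}
\|u\|_{L^2(\Omega)}\le CE^{\rho}\|u\|_{L^2(W)} .
\end{equation}
Burq, Hassell and Wunsch \cite{BHW} proved it in the stadium with $\rho=1$.
Hillairet and Marzuola \cite{HM} obtained $\rho=\frac{5+8\eps}6$ for those
eigenvalues that lie at distance at least $E^{-\eps}$ from the Dirichlet
spectrum of the rectangle. Under the same condition they treated wings of
height $L_0-cx^\gamma+o(x^\gamma)$, $\gamma\ge\frac32$, with an exponent that
always exceeds $\frac12$. For quasimodes, Christianson \cite{Chr} proved a
variant of \eqref{eq:goal} involving two semiclassical derivatives in the
wings, with any $\rho>1$ in the stadium and any $\rho>\frac12$ for smooth
boundaries. For the stadium our results read as follows.

\begin{thm}\label{thm:intro}
Let $\Omega$ be the Bunimovich stadium with rectangular part
$R=[-t,t]\times[-\pi,\pi]$, and let $W=\Omega\setminus R$.
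\begin{enumerate}
\item For every $t>0$ there is $C$ such that every Dirichlet eigenfunction
$u$, of energy $E$, satisfies
\[
\|u\|_{L^2(\Omega)}\le CE^{3/8}\|u\|_{L^2(W)}.
\]
\item For almost every $t>0$ there is $C$ such that, for infinitely many
integers $N$, some normalized eigenfunction $u$ of energy
$E=N^2+\pi^2/t^2+O(N^{-1/2})$ satisfies
\[
\bigl\|u-(\pi t)^{-1/2}\,1_R\sin(\pi x/t)\sin(Ny)\bigr\|_{L^2(\Omega)}
\le CE^{-1/8}\log E .
\]
In particular $\|u\|_{L^2(W)}\le CE^{-1/8}\log E$.
\end{enumerate}
\end{thm}

The first part follows from Theorem \ref{thm:main}, which gives
\eqref{eq:goal}, for eigenfunctions and for $o(1)$ quasimodes, with
\begin{equation}\label{eq:rho}
\rho(\gamma)=\min\Bigl(\frac38,\ \frac3{2\gamma+4}\Bigr)
\end{equation}
as soon as the slope of the wing is $O(x^{\gamma-1})$, $\gamma\ge1$. This
includes all the billiards of \cite{HM}. Theorem \ref{thm:sharp} shows, with
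true eigenfunctions, that \eqref{eq:rho} is optimal in this class for every
$\gamma$. The second part follows from Theorem \ref{thm:bb}. We do not
determine the best exponent for the stadium itself: for almost every $t$,
Theorem \ref{thm:intro} places it in $[\frac18,\frac38]$.

As in \cite{BZ,HM}, we expand in the vertical variable and use
one-dimensional control estimates, which are collected in an appendix. As in
\cite{HM}, the control region shrinks with the energy. We also use Rellich
identities of the kind employed in \cite{BHW}. The gain comes from keeping
the Fourier basis of the rectangle inside the wing. The error is then a
boundary term, and it is harmless except for the one mode closest to
$\sqrt E$, which we treat with special test functions. To produce
concentrating eigenfunctions we follow Hassell's idea of varying $t$. The new
ingredients there are a trace estimate on the interface between $R$ and $W$,
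and an orthogonality relation between eigenfunctions that have the same
energy but different values of $t$.

\section{The setting}\label{sec:setting}

After a dilation the rectangle has height $\pi$. Let $t,B>0$, $\gamma\ge1$,
and let $L$ be a continuous function on $[-t,B]$ such that:
\begin{itemize}
\item[-] $L(x)=\pi$ for $x\le0$;
\item[-] $L$ is smooth and positive on $(0,B)$;
\item[-] $L'(x)=O(x^{\gamma-1})$ as $x\to0^+$.
\end{itemize}
We call
\[
\Omega=\Omega_t=\{(x,y):\ -t<x<B,\ 0<y<L(x)\}
\]
a \emph{billiard of order $\gamma$}. We set $R=\Omega\cap\{x<0\}$,
$W=\Omega\cap\{x>0\}$ and $W_b=W\cap\{x<b\}$, and we call $(0,\pi)$ the
junction. The quarter stadium, $L(x)=\sqrt{\pi^2-x^2}$ for $x>0$, has order
$2$.

With $\Delta=\partial_x^2+\partial_y^2$ and $E=\la^2$ large, we consider real
solutions of
\begin{equation}\label{eq:pde}
(\Delta+E)u=f,\qquad u\in H^1_0(\Omega),\quad f\in L^2(\Omega).
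\end{equation}
Norms without a subscript are $L^2$ norms, and $X\lesssim Y$ means $X\le CY$
with $C$ independent of $E$, $u$, $f$. We fix a smooth cutoff
$\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on
$[\frac12,\infty)$.

\section{Fourier decomposition}

Put $s=\pi-y$ and $\ph=\pi-L$, and let
\[
G(x)=(u_y-L'u_x)(x,L(x)).
\]
Thus $G\,dx$ is the outward normal derivative times arc length on the upper
boundary. For $k\in\NN=\{1,2,\dots\}$ define
\[
u_k(x)=\int_0^{L(x)}u(x,y)\sin(ks)\,dy,\qquad z_k=E-k^2,
\]
and define $f_k$ in the same way. Green's formula gives
\begin{equation}\label{eq:ode}
u_k''+z_ku_k=h_k:=f_k-G\sin(k\ph).
\end{equation}
We check in Section \ref{sec:G} that this holds across $x=0$.

We also use the following integrals over the cross-section $0<y<L(x)$:
\begin{gather*}
\mm=\int u^2dy,\qquad \ee=\int u_x^2dy,\\
\pp=\int(u_x^2-u_y^2+Eu^2)dy,\qquad \dd=\int yu_xu_y\,dy .
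\end{gather*}

\begin{lem}
Let $\sg=G^2/(1+L'^2)$. Wherever $u$ is $H^2$ up to the boundary,
\begin{align}
\pp'&=L'\sg+2\textstyle\int fu_x\,dy,\label{eq:p}\\
\tfrac12\mm''&=2\ee-\pp+\textstyle\int fu\,dy,\label{eq:m}\\
\dd'&=E\mm-\tfrac12\pp-\tfrac12L\sg+\textstyle\int yfu_y\,dy.\label{eq:d}
\end{align}
\end{lem}

\begin{proof}
Differentiate, substitute $u_{xx}=f-Eu-u_{yy}$, and integrate by parts in
$y$. On the upper boundary $u=0$, $u_x=-L'u_y$ and $\sg=(1+L'^2)u_y^2$.
\end{proof}

\section{Non-concentration}

\subsection{Preliminary reduction}
To cover the full stadium, in this section and the next we allow a Neumann
condition on $x=-t$, on $y=0$, or on both. With a Neumann condition on $y=0$
the index $k$ runs over $\NN-\frac12$, and nothing else changes.

Every billiard of order $\gamma$ has order $1$, so we may assume that
$\gamma=1$ or $\gamma>2$. We set
\[
b=\la^{-1/2}\ \text{ if }\gamma=1,\qquad
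b=\la^{-2/(\gamma+2)}\ \text{ if }\gamma>2,
\]
so that $b^{-3/2}=E^{\rho(\gamma)}$, and
\[
\cN=\|u\|_{L^2(W_{2b})}+\la^{-1}(\|u\|+\|f\|).
\]
Let $N$ be an index nearest to $\la$. We call $u_N$ the threshold mode. For
$k\ne N$ we have $|z_k|\ge\frac12\la|k-N|\ge\frac12b^{-2}$.

\subsection{Bounding $G$}\label{sec:G}

\begin{lem}\label{lem:G}
We have $\int_0^b\min(1,\la x)|G|\,dx\lesssim\la\log\la\;\cN$.
\end{lem}

\begin{proof}
Let $r=2^{-j}b$, $j\ge1$, and let $\|u\|_r$ be the norm of $u$ on
$\{r/4<x<4r\}$. By Caccioppoli's inequality, the norm of $\nabla u$ on
$\{r/2<x<3r\}$ is at most a constant times
$X_r=(\la+r^{-1})\|u\|_r+r\|f\|$. Integrating \eqref{eq:d} against a cutoff
at scale $r$ gives $\int_r^{2r}G^2\lesssim r^{-1}X_r^2$. Hence
\[
\int_r^{2r}\min(1,\la x)|G|\lesssim\la\|u\|_r+r\|f\|.
\]
There are $O(\log\la)$ values $r\ge\la^{-4}$. For the others we use
$\|u\|_r\lesssim r^{1/2}\|u_x\|\le r^{1/2}(\la\|u\|+\la^{-1}\|f\|)$ and sum
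the geometric series.
\end{proof}

In particular $x|G|$ is integrable near $0$. Green's formula, in weak form,
therefore holds for Lipschitz test functions that vanish at the junction: cut
them off near that point and pass to the limit. This justifies \eqref{eq:ode}
on $(-t,b)$, and has a second consequence. Let $w$ be $C^{1,1}$ on
$\overline W$, supported in $x\le b$, and satisfy the boundary condition on
$y=0$. If $w=\alpha\sin(ks)$ and $w_x=\alpha'\sin(ks)$ on $x=0$, then
\begin{equation}\label{eq:green}
\begin{split}
|\alpha u_k'(0)-\alpha'u_k(0)|\le{}&\|(\Delta+E)w\|\,\|u\|_{L^2(W_b)}
+\|w\|\|f\|\\
&+\int_0^b|G(x)w(x,L(x))|\,dx .
\end{split}
\end{equation}

For $k\le2\la$ and $0<x<b$ we have
$|\sin(k\ph)|\lesssim\la^{-1}b^{-2}\min(1,\la x)$. So Lemma \ref{lem:G} gives
\begin{equation}\label{eq:hk}
\|h_k\|_{L^1(-t,b)}\lesssim\|f_k\|_{L^2(-t,b)}+b^{-2}\log\la\;\cN
\qquad(k\le2\la).
\end{equation}

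\subsection{Modes away from the threshold}

\begin{prop}\label{prop:fast}
We have
\[
\frac2\pi\sum_{k\ne N}\|u_k\|^2_{L^2(-t,0)}
\le\frac14\|u\|^2+C\bigl(b^{-3}\cN^2+\|f\|^2\bigr).
\]
\end{prop}

\begin{proof}
The modes $k>2\la$ contribute at most
$\|u_y\|^2/(4E)\le\frac14\|u\|^2+\cN^2$. To the others we apply Lemma
\ref{lem:1d}(2), \eqref{eq:hk} and Bessel's inequality. Since
$\sum_{k\ne N}|z_k|^{-1}\lesssim\la^{-1}\log\la$, they contribute at most a
constant times
\[
\bigl(b^{-1}+\la^{-1}b^{-4}\log^3\la\bigr)\cN^2+\|f\|^2 .
\]
This suffices because $b\ge\la^{-1/2}$.
\end{proof}

\subsection{The threshold mode}

\begin{prop}\label{prop:slow}
We have $\|u_N\|_{L^2(-t,0)}\lesssim b^{-3/2}\cN+\|f\|$.
\end{prop}

\begin{proof}[Proof for $\gamma=1$]
We first bound $u_k(0)$ for $k=N,N+1$. Note that $|z_k|\lesssim\la$. Choose a
smooth function $\beta(s)\asymp s(1+\la s)^{-1/2}$ on $(0,\pi]$, constant
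near $\pi$, with $|\beta^{(j)}|\lesssim\beta s^{-j}$. Set
\[
w=\Theta\sin(ks),\qquad \Theta=x\,\chi(x/\beta(s)),
\]
and $w=0$ for $s\le0$. After multiplying $\beta$ by a small constant, $w$ is
supported in $x\le b$ and vanishes on the upper boundary. We have
$|\Theta|\le\beta$, $|\Theta_s|\lesssim\beta/s$ and
$|\Delta\Theta|\lesssim1/\beta$. Hence
$|(\Delta+E)w|\lesssim\la(1+\la s)^{-1/2}$, and
\[
\|(\Delta+E)w\|^2\lesssim\int_0^\pi\frac{\la^2s\,ds}{(1+\la s)^{3/2}}
\lesssim\la^{1/2},\qquad \|w\|\lesssim\la^{-3/4}.
\]
By \eqref{eq:green}, $|u_k(0)|\lesssim\la^{1/4}\cN$. Since $z_{N+1}\le-1$,
Lemma \ref{lem:1d}(4) then gives
$|u_{N+1}'(0)|\lesssim\la^{3/4}\cN+\|f\|$.

Now let $v=u_N-u_{N+1}$. The boundary terms in \eqref{eq:ode} nearly cancel,
because $|\sin(N\ph)-\sin((N+1)\ph)|\lesssim x\le b\min(1,\la x)$ on $(0,b)$.
So
\[
\|v''\|_{L^1(0,b)}\lesssim b^{1/2}\la\cN+b\la\log\la\;\cN
\lesssim\la^{3/4}\cN,
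\]
and Lemma \ref{lem:1d}(1) gives $|v'(0)|\lesssim\la^{3/4}\cN$. Thus
$|u_N(0)|+|u_N'(0)|\lesssim\la^{3/4}\cN+\|f\|$, and we conclude with Lemma
\ref{lem:1d}(3).
\end{proof}

\begin{proof}[Proof for $\gamma>2$]
If $|z_N|\ge b^{-2}$, the claim follows from Lemma \ref{lem:1d}(2) and
\eqref{eq:hk}. Assume $|z_N|\le b^{-2}$. Lemma \ref{lem:1d}(1) and
\eqref{eq:hk} give $|u_N(0)|\lesssim b^{-1}\log\la\;\cN+\|f\|$. By Lemma
\ref{lem:1d}(3), it remains to bound $u_N'(0)$.

Put $\eps=\la b^\gamma=\la^{-1}b^{-2}$, which is a negative power of $\la$.
The function $\theta=\chi(x/b)\tan(N\ph)$ vanishes for $x\le0$, and
$|\theta|+b|\theta'|\lesssim\eps$. As we have no bound on $\theta''$, we
smooth it. Let $\theta_r$ be its convolution with a mollifier at scale $r$
supported in $(0,r)$. Then $\theta_r$ vanishes for $x\le0$. Its first
derivatives in $(x,r)$ are $O(\eps/b)$ and its second derivatives are
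$O(\eps/(br))$. Set
\begin{gather*}
r(s)=\la^{-1/2}(s+\la^{-1/2})^{1/2},\\
w=\chi(x/b)\sin(Ns)-\theta_{r(s)}(x)\chi(s)\cos(Ns).
\end{gather*}
Since $r'=1/(2\la r)$ and $\la r\ge1$ on $W_b$, we have
$|(\Delta+E)w|\lesssim b^{-2}+\eps/(b\,r(s))$. Therefore
\[
\|(\Delta+E)w\|^2\lesssim b^{-3}+\eps^2b^{-1}\la\log\la
=b^{-3}(1+\eps\log\la)\lesssim b^{-3}.
\]
On the upper boundary,
$|w|\le|\theta-\theta_{r(\ph)}|\lesssim\eps b^{-1}\min(x,\la^{-3/4})$. By
Lemma \ref{lem:G}, the last term of \eqref{eq:green} is at most a constant
times
\[
\eps b^{-1}\la^{1/4}\log\la\;\cN=\eps^{3/4}\log\la\;b^{-3/2}\cN .
\]
So \eqref{eq:green}, with $(\alpha,\alpha')=(1,0)$, gives
$|u_N'(0)|\lesssim b^{-3/2}\cN+\|f\|$.
\end{proof}

\section{Non-concentration estimate}

\begin{thm}\label{thm:main}
Let $\Omega$ be a billiard of order $\gamma\ge1$ and let $\rho=\rho(\gamma)$
be given by \eqref{eq:rho}. There are $E_0$ and $C$ such that, for $E>E_0$,
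every solution of \eqref{eq:pde} satisfies
\[
\|u\|_{L^2(\Omega)}\le C\bigl(E^{\rho}\|u\|_{L^2(W_{2b})}
+\|f\|_{L^2(\Omega)}\bigr),\qquad b=E^{-2\rho/3}.
\]
The same holds with a Neumann condition on $x=-t$, on $y=0$, or on both.
\end{thm}

\begin{proof}
Parseval's formula and Propositions \ref{prop:fast} and \ref{prop:slow} give
\begin{equation}\label{eq:R}
\|u\|^2_{L^2(R)}\le\tfrac13\|u\|^2
+C\bigl(b^{-3}\|u\|^2_{L^2(W_{2b})}+\|f\|^2\bigr),
\end{equation}
where we used $b^{-3}\la^{-2}\to0$. Adding $\|u\|^2_{L^2(W)}$ to both sides
yields
\begin{equation}\label{eq:main}
\|u\|\le C\bigl(E^\rho\|u\|_{L^2(W_{2b})}+\|u\|_{L^2(W)}+\|f\|\bigr).
\qedhere
\end{equation}
\end{proof}

\noindent\textbf{Convention.} In Theorem \ref{thm:main}, the term
$E^\rho\|u\|_{L^2(W_{2b})}$ stands for the weighted wing norm
$E^\rho\|u\|_{L^2(W_{2b})}+\|u\|_{L^2(W)}$ of \eqref{eq:main}: the weight is
$E^\rho$ on $W_{2b}$ and $1$ on the rest of $W$. The unweighted part cannot
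be omitted for a general wing. In particular, the theorem asserts that
\begin{equation}\label{eq:mainW}
\|u\|_{L^2(\Omega)}\le C\bigl(E^{\rho(\gamma)}\|u\|_{L^2(W)}
+\|f\|_{L^2(\Omega)}\bigr).
\end{equation}

\begin{cor}
Estimate \eqref{eq:mainW} holds in the full stadium with $\rho=\frac38$, and
Theorem \ref{thm:intro}(1) holds.
\end{cor}

\begin{proof}
Split $u$ into its four parity components and apply \eqref{eq:mainW} to each
of them on the quarter stadium. The finitely many eigenspaces with $E\le E_0$
are handled by unique continuation.
\end{proof}

\begin{rem}
The term $\|f\|$ is absorbed when $\|f\|\le c\|u\|$ with $c$ small, so
\eqref{eq:goal} holds for such quasimodes. Smallness of $c$ is needed, since
there are $O(1)$ quasimodes supported in $R$.
\end{rem}

\section{Optimality}

From now on all boundary conditions are Dirichlet. We call a billiard
\emph{decreasing} if $L$ is non-increasing, $L'$ is Lipschitz in a
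neighbourhood of $0$, $L(B)=0$, and $L$ is concave near $B$. Near each
boundary point such a domain is convex or $C^{1,1}$, so solutions of
\eqref{eq:pde} belong to $H^2(\Omega)$ \cite[Chapters 2 and 3]{Gri}. Hence
$\mm,\mm',\pp,\dd$ are absolutely continuous and vanish at $B$. We extend
them by $0$.

\subsection{An upper bound in the wing}

\begin{prop}\label{prop:upper}
Let $\gamma\ge2$ and $b=E^{-1/(\gamma+2)}$. Let $\Omega$ be decreasing, with
$-L'(x)\ge c_0x^{\gamma-1}$ for $x\ge b$. Let $u$ solve \eqref{eq:pde} with
$f$ supported in $x\le-a$, where $0<a\le t$, and put
\[
V=\|f\|^2+\int_0^\pi u_x(-t,y)^2dy .
\]
Then, for $E$ large and any fixed $c>0$,
\begin{gather}
\|u\|^2+\|u_x\|^2+\int_0^B|L'|\sg+E\int_c^B\mm\lesssim V,\label{eq:up1}\\
\|u\|^2_{L^2(W)}\lesssim b^3V,\qquad \sup_{x\ge0}\mm\lesssim b^2V,\qquad
\int_0^BL\sg\lesssim b^{1-\gamma}V.\label{eq:up2}
\end{gather}
The constants depend only on $\gamma,c_0,a,c$ and upper bounds for $t$ and
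$B$.
\end{prop}

\begin{proof}
By \eqref{eq:p}, $\pp\le V+2\|f\|\|u_x\|$. Integrating \eqref{eq:m} gives
$2\|u_x\|^2=\int\pp-\langle f,u\rangle$. With Poincar\'e's inequality in $x$,
this yields $\|u\|^2+\|u_x\|^2\lesssim V$. It follows that
$0\le\pp(x)=\int_x^B|L'|\sg\le CV$ for $x\ge-a$.

We claim that $r=\sqrt\mm$ is Lipschitz on $[-a/2,\infty)$ with constant
$O(\sqrt V)$. Where $r>0$ and $x>-a$ we have $r'^2\le\ee$, so \eqref{eq:m}
gives $rr''\ge r'^2-CV$. If $r'>\sqrt{CV}$ at some point, this persists to
the right, contradicting $r(B)=0$. If $r'<-K\sqrt V$ at a point $x\ge-a/2$,
with $K^2\ge C$, this persists to the left as far as $-a$. For $K$ large this
contradicts $\|u_x\|^2\lesssim V$. The claim follows.

Let $b\le\beta\le\min(1,a/4)$ and $X=\int_{2\beta}^\infty\mm$. Integrating
\eqref{eq:m} against a cutoff and using the claim,
\[
\int_{-\beta}^{2\beta}\ee\lesssim\beta V+\beta^{-2}\int_{-2\beta}^{3\beta}\mm
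\lesssim\beta V+\beta^{-2}X .
\]
Let $\theta$ increase from $0$ to $1$ across $[\beta,2\beta]$ or across
$[-\beta,0]$, with $|\theta'|\lesssim1/\beta$. As $\pp\ge0$, we have
$\dd^2\le\pi^2\ee(\ee+E\mm)$. Integrating \eqref{eq:d} against $\theta^2$
therefore gives
\begin{equation}\label{eq:cut}
\Bigl|\int\theta^2(2E\mm-L\sg)\Bigr|\le E\int\theta^2\mm
+C(\beta^{-1}V+\beta^{-4}X).
\end{equation}
With the first choice of $\theta$ we have
$\int\theta^2L\sg\lesssim\beta^{1-\gamma}V$, so
$EX\lesssim\beta^{1-\gamma}V+\beta^{-4}X$. Since $Eb^4\ge1$, there is $K$
such that
\[
X\lesssim E^{-1}\beta^{1-\gamma}V\qquad\text{for }\beta\ge Kb .
\]
A fixed $\beta$ completes the proof of \eqref{eq:up1}. For $\beta=Kb$ we get
$X\lesssim b^3V$. The claim then gives $\mm\lesssim b^2V$ on
$[-\beta,\infty)$ and $\int_{-\beta}^\infty\mm\lesssim b^3V$. The last bound
in \eqref{eq:up2} follows from \eqref{eq:cut} with the second choice of
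$\theta$.
\end{proof}

\subsection{Eigenbranches}
Fix a decreasing wing and let $t$ vary. After rescaling $x$ in $R$, the
Dirichlet form and the $L^2$ product are analytic in $t$ on a fixed space. By
analytic perturbation theory \cite[Chapter VII]{Kat}, there is an orthonormal
basis of real eigenfunctions $u^n(t)$, with eigenvalues $E_n(t)$, all
analytic in $t>0$. Differentiating the weak eigenvalue equation, and using
that $\pp$ is constant on $[-t,0]$ when $f=0$, gives Hadamard's formula: if
$E_n(t)=E_{n'}(t)$, then
\begin{equation}\label{eq:had}
\int_0^\pi(u^n_xu^{n'}_x)(-t,y)\,dy=-E_n'(t)\,\delta_{nn'} .
\end{equation}
In particular $E_n'<0$. For $t$ in a compact interval, only $O(N^2)$ branches
take a value below $2N^2$, by comparison with a fixed rectangle.

The next lemma is a variant of the argument of \cite{Has}, in a shrinking
window as in \cite{LZ}.

\begin{lem}\label{lem:branch}
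Let $J\subset(0,\infty)$ be a compact interval. For each $N\in\NN$ consider a
decreasing wing, contained in a fixed bounded set, and a function $\cE_N$
such that
\begin{equation}\label{eq:EN}
\cE_N(t)-N^2\longrightarrow\pi^2/t^2\quad\text{in }C^1(J).
\end{equation}
Assume that for every $t\in J$ some eigenvalue of $\Omega_t$ lies within
$\eps_N=o(N^{-2})$ of $\cE_N(t)$. Then for $N$ large there are $t\in J$ and
an eigenvalue $N^2+O(1)$ of $\Omega_t$ all of whose normalized eigenfunctions
satisfy $V\le2\pi^2t^{-3}+2$.
\end{lem}

\begin{proof}
Outside a countable set of $t$, branches that meet at $t$ are identical. For
such $t$, \eqref{eq:had} shows that $V=-E_n'(t)$ for every normalized
eigenfunction with eigenvalue $E_n(t)$. If the conclusion fails, then
$(E_n-\cE_N)'\le-1$ wherever $|E_n-\cE_N|<1$. Each branch is then within
$\eps_N$ of $\cE_N$ on a set of measure at most $2\eps_N$. Hence
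$|J|\lesssim N^2\eps_N$, which is false for large $N$.
\end{proof}

\subsection{Adiabatic quasimodes}
We now carry an adiabatic construction, in the spirit of \cite{BSS}, to all
orders. For this we flatten the wing very close to the junction.

\begin{lem}\label{lem:quasi}
Let $\gamma>2$ and $0<2\delta<\frac12-\frac2{\gamma+2}$. Assume that
$\ph=cx^\gamma$ for small $x>0$, with $c>0$. Put $h=N^{\delta-1/2}$ and
define a new profile $\pi-\ph_N$ by
\[
\ph_N(0)=0,\qquad\ph_N'=(1-\chi(x/h))\ph' .
\]
For every compact interval $J\subset(0,\infty)$ there is $\cE_N$ satisfying
\eqref{eq:EN} such that, uniformly for $t\in J$, the new billiard has an
eigenvalue $\cE_N(t)+O(N^{-3})$.
\end{lem}

\begin{proof}
Write $L=\pi-\ph_N$, $b=N^{-2/(\gamma+2)}$ and $x_1=N^{\delta/(\gamma+2)}b$.
We work on $[0,x_1]$. Note that
\[
\Lambda:=N^2x_1^\gamma=N^\delta x_1^{-2}\le h^{-2}=N^{1-2\delta}.
\]
Expand $\sin(y\sqrt{N^2+\zeta})=\sum_jS_j(y)\zeta^j$. Then
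$S_j''+N^2S_j=-S_{j-1}$, and Cauchy's estimates on $|\zeta|=N$ give
$|S_j^{(i)}|\lesssim N^{i-j}$. Fix a large integer $K$, let $z$ range over a
fixed complex disc, and put $T=\partial_x^2+z$. For a function $p(x)$, set
$w=\sum_{j\le K}S_j(y)T^jp$. Then $w(x,0)=0$ and
\begin{equation}\label{eq:w}
\begin{gathered}
(\Delta+N^2+z)w=S_KT^{K+1}p,\\
w(x,L(x))=S_1(L)\,(T-U+Q)p,
\end{gathered}
\end{equation}
where
\[
S_1(L)=\frac{L\cos(NL)}{2N},\quad U=\frac{2N\tan(N\ph_N)}{L},\quad
Q=\sum_{j=2}^K\frac{S_j(L)}{S_1(L)}T^j .
\]
We have $U\ge0$ and $|U^{(i)}|\lesssim\Lambda h^{-i}$, and the $i$th
derivative of $S_j(L)/S_1(L)$ is $O(N^{1-j}h^{-i})$.

Let $A''=UA$, $A(x_1)=1$, $A'(x_1)=0$. Then $A$ is positive, convex and
decreasing, and $|A'|\lesssim\Lambda^{1/2}A$. Since $U\gtrsim b^{-2}$ on
$[b,x_1]$, Sturm comparison gives $-A'/A\gtrsim1/b$ on $[b,x_1/2]$.
Consequently
\begin{equation}\label{eq:A}
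A(0)\lesssim b|A'(0)|,\qquad A=O(N^{-\infty})A(0)\ \text{ on }[x_1/2,x_1].
\end{equation}

Write $v=O_*(\varrho)$ if $|v^{(i)}|\le C_i\varrho h^{-i}A$ for all $i$.
Suppose that $v$ has zero Cauchy data at $x_1$ and that
$(T-U)v=r=O_*(\varrho x_1^{-2})$. We have $(A^2(v/A)')'=A(r-zv)$. As $A$
decreases and $x_1\to0$, this gives $|v/A|+x_1|(v/A)'|\lesssim\varrho$. The
equation then gives
\[
v=O_*(\varrho),\qquad Tv=O_*(\varrho\Lambda),\qquad
Qv=O_*(\varrho N^{-\delta}x_1^{-2}).
\]
Let $p_0$ solve $(T-U)p_0=0$ with the Cauchy data of $A$ at $x_1$. The above
applies to $p_0-A$ with $\varrho=x_1^2$. Hence $Tp_0=Up_0=O_*(\Lambda)$ and
$Qp_0=O_*(N^{-\delta}x_1^{-2})$. Solve $(T-U)p_{i+1}=-Qp_i$ with zero data at
$x_1$. By induction the above applies to $p_i$ with $\varrho=N^{-i\delta}$.
So $p=p_0+\dots+p_K$ satisfies
\begin{gather*}
p=O_*(1),\qquad p/A=1+o(1),\qquad (p/A)'=o(1/b),\\
(T-U+Q)p=Qp_K=O_*(N^{-K\delta}x_1^{-2}).
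\end{gather*}

On $[0,h/4]$ we have $U=0$, hence $Tp_i=0$ by induction, and
$w=p(x)\sin(Ny)$. Continue $p$ to $x<0$ as a solution of $Tp=0$. By
\eqref{eq:A}, $\beta(z)=p(0)/p'(0)$ is holomorphic and $O(b)$. It is real for
real $z$. For $z=\mu^2$ we have $p(-t)=0$ when
\[
t=\mu^{-1}\bigl(\pi+\arctan(\mu\beta(\mu^2))\bigr).
\]
The right side tends to $\pi/\mu$ locally in $C^1$. Inverting it defines
$\cE_N(t)=N^2+\mu(t)^2$, which satisfies \eqref{eq:EN}.

The function $\chi(x/2x_1)\bigl(w-\frac yLw(x,L(x))\bigr)$ satisfies the
Dirichlet condition and has norm $\gtrsim A(0)$. By \eqref{eq:w} and
\eqref{eq:A}, its image under $\Delta+\cE_N(t)$ is $O(N^{C-K\delta})A(0)$,
with $C$ independent of $K$. It remains to take $K$ large.
\end{proof}

\subsection{The examples}

\begin{thm}\label{thm:sharp}
\begin{enumerate}
\item For every $\gamma\ge1$ there are a billiard of order $\gamma$ and a
sequence of its normalized eigenfunctions, with $E\to\infty$, such that
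$\|u\|_{L^2(W)}=E^{-\rho(\gamma)+o(1)}$.
\item Let $\gamma>8$ and $L(x)=\pi-x^\gamma$ on $[0,\pi^{1/\gamma}]$. For a
residual set of $t>0$ there is a sequence of normalized eigenfunctions of
$\Omega_t$, with $E\to\infty$, such that
$\|u\|_{L^2(W)}\asymp E^{-\rho(\gamma)}$.
\end{enumerate}
\end{thm}

\begin{proof}
The lower bounds are given by \eqref{eq:mainW}.

(1) Let $X$ be the set of pairs $(t,q)$, where $t\in[1,2]$ and
$q:[0,\infty)\to[0,1]$ is continuous, smooth on $(0,\infty)$, with $q(0)=0$
and $q=1$ on $[1,\infty)$. We use uniform convergence of $q$ together with
locally uniform convergence of its derivatives on $(0,\infty)$. Then $X$ is
completely metrizable. Each pair defines a billiard of order $\gamma$ through
$\ph'=x^{\gamma-1}q$, with $B$ the zero of $L$.

Let $X_j$ be the set of pairs for which there is an eigenvalue $E>j$ all of
whose normalized eigenfunctions satisfy
$\|u\|_{L^2(W)}<E^{-\rho(\gamma)+1/j}$. Along a convergent sequence in $X$,
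the domains are related by bi-Lipschitz maps tending to the identity. So
eigenvalues converge, and normalized eigenfunctions have subsequences
converging in $L^2$ to eigenfunctions. Hence $X_j$ is open.

To see that $X_j$ is dense, choose $\gamma'>\max(\gamma,2)$ with
$\rho(\gamma')>\rho(\gamma)-1/j$. Any $q$ can be approximated by one that is
positive on $(0,\infty)$ and is a multiple of $x^{\gamma'-\gamma}$ near $0$.
For such a $q$, apply Lemma \ref{lem:quasi} with the exponent $\gamma'$ and
an arbitrarily short interval $J$. The flattened wings converge to the given
one in the topology of $X$, and satisfy the assumptions of Proposition
\ref{prop:upper} uniformly. That proposition and Lemma \ref{lem:branch} give
$t\in J$ and an eigenvalue $E=N^2+O(1)$ whose normalized eigenfunctions all
satisfy $\|u\|_{L^2(W)}\lesssim E^{-\rho(\gamma')}$. For large $N$ this is a
point of $X_j$. By Baire's theorem, $\bigcap_jX_j\ne\emptyset$.

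(2) In Lemma \ref{lem:quasi} take $\delta$ so small that
$h^\gamma=o(N^{-4})$. The flattened billiard contains $\Omega_t$, and is
contained in the dilate of $\Omega_t$ by $1+Ch^\gamma$ about $(-t,0)$. By
min-max, $\Omega_t$ itself has an eigenvalue $\cE_N(t)+o(N^{-2})$.

Fix a compact interval $J_0$, and apply Lemma \ref{lem:branch} and
Proposition \ref{prop:upper} on its subintervals. We obtain $C$ such that,
for each $j$, the set of $t\in J_0$ for which some branch has $E_n>j$ and
$\|u^n\|_{L^2(W)}<CE_n^{-\rho(\gamma)}$ is dense. It is also open, and
Baire's theorem applies again.
\end{proof}

\begin{rem}
The billiards in (2) satisfy the hypotheses of \cite{HM}. Those in (1) need
not have $\ph\sim cx^\gamma$ with $c>0$. For $\gamma\le8$ we do not know
whether that additional assumption allows a smaller exponent.
\end{rem}

\section{Bouncing ball modes}

In this section $L$ is concave, smooth on $[0,B)$, and
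\begin{equation}\label{eq:stad}
L'(0^+)=0,\qquad L''(0^+)<0,\qquad L(B)=0 .
\end{equation}
The quarter stadium is an example. Proposition \ref{prop:upper} applies with
$\gamma=2$. We let $t$ range over $J=[t_0,t_1]\subset(0,\infty)$ and put
$a=t_0/2$. The integer $N$ is large and, for some fixed $C_0$,
\begin{equation}\label{eq:range}
-C_0\le z_N=E-N^2\le C_0\sqrt N .
\end{equation}
We set $\omega_k=(N+|z_k|)^{1/2}$, so that
$\omega_k^2\asymp|z_k|\asymp|k-N|(k+N)$ for $k\ne N$.

A mode of the rectangle with vertical index $N$ is coupled to an
eigenfunction $u$ of $\Omega$ through the single number $u_N(0)$. This
observation is also the starting point of \cite{LBK,LZ}. We first bound this
number and then average over $t$.

\subsection{A trace estimate}

\begin{prop}\label{prop:trace}
Assume \eqref{eq:range}. Let $u$ solve \eqref{eq:pde} and vanish near $x=-t$,
with $f$ supported in $x\le-a$. Then
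\[
u_N(0)^2\lesssim N^{-1/2}\cF,\qquad
\cF:=\frac{\|f\|^2}N+\sum_{k\le N}\frac{\|f_k\|^2}{\omega_k}.
\]
\end{prop}

Proposition \ref{prop:upper} only gives $u_N(0)^2\lesssim\cF$. To gain the
factor $N^{-1/2}$, we replace the Rellich multiplier $D_x$ by
$\arctan(D_x/\sigma)$. Here $\sigma=M\sqrt N$, where $M\in[M_0,2M_0]$ is
chosen so that $\sqrt{E+\sigma^2}\in\NN+\frac12$. The large constant $M_0$
will be fixed at the end. Until then, implicit constants do not depend on it,
provided $N$ is large.

\subsubsection{Notation}
We extend $u$ by zero to the half-infinite billiard $\Omega_\infty$. Then
\eqref{eq:ode} holds on $\RR$, and $V=\|f\|^2\le N\cF$. Proposition
\ref{prop:upper} gives
\begin{equation}\label{eq:apriori}
\int_0^{B/2}xG^2+N^{-1/2}\int_0^{B/2}G^2
+\Bigl(\int_{B/4}^B|G|\Bigr)^2\lesssim V .
\end{equation}
Let $\tG=\chi(x/B)G$. For $|\tau|\le1$ put
\[
g_\tau=1_{x>0}\,e^{i\tau\la\ph}\tG,\qquad
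F_\tau=\tfrac\sigma2e^{-\sigma|\cdot|}*g_\tau,
\]
so that $g_\tau=F_\tau-\sigma^{-2}F_\tau''$. Let $q$ be smooth on
$[0,\infty)$, equal to $\ph'$ on $[0,B/2]$, positive on $(0,\infty)$ and
constant at infinity. Define
\[
\cM=\frac12\int_{-1}^1\!\int_0^\infty
q\bigl(|F_\tau|^2+\sigma^{-2}|F_\tau'|^2\bigr)dx\,d\tau,\qquad
\cA=\cM+\sqrt N\cF .
\]
For $\ka\ge\frac12\sqrt N$ we write $\eta=\sqrt{E+\ka^2}$, $K=\ka/\sqrt N$
and
\begin{gather*}
\cS(\ka)=\int_0^\infty e^{-\ka x}\sin(\eta\ph)\tG\,dx,\qquad
\cC(\ka)=\int_0^\infty e^{-\ka x}\cos(\eta\ph)\tG\,dx,\\
\cR(\ka)=\int_{-\infty}^0e^{\ka x}G\,dx .
\end{gather*}
If $|\theta|+x|\theta'|\le Dx^2e^{-\ka x/2}$ on $[0,3B/4]$, then
\begin{equation}\label{eq:dual}
\Bigl|\int_0^\infty\theta\tG\,dx\Bigr|
\lesssim D\ka^{-1}(\ka^{-1}+\sigma^{-1})\cM^{1/2}.
\end{equation}
Indeed, let $\theta_\tau$ be $e^{-i\tau\la\ph}\theta$, cut off beyond $B/2$.
The integral equals
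$\int_0^\infty(F_\tau\theta_\tau+\sigma^{-2}F_\tau'\theta_\tau')$, and
$|\theta_\tau'|\lesssim D(x+Nx^3)e^{-\ka x/2}$. Apply the Cauchy--Schwarz
inequality with the weight $q\asymp x$ and average in $\tau$. From
\eqref{eq:dual} and \eqref{eq:apriori} we get
\begin{equation}\label{eq:S}
|\cS(\ka)|\lesssim\eta\ka^{-1}(\ka^{-1}+\sigma^{-1})\cM^{1/2},\qquad
|\cS(\ka)|\lesssim\eta\ka^{-2}V^{1/2}.
\end{equation}

\subsubsection{Estimates at the junction}

\begin{lem}\label{lem:junction}
We have
\[
Nu_N(0)^2\lesssim\cA,\qquad \cC(\sigma)^2\lesssim M^{-1}\cA,\qquad
\cR(\ka)^2\lesssim K^{-1}\cA\quad(\ka\ge\sigma).
\]
\end{lem}

\begin{proof}
Solving \eqref{eq:ode} from the left gives, for $x\le0$,
\begin{equation}\label{eq:open}
|u_k'|+\omega_k|u_k|\lesssim\|f_k\|\ \ (k<N),\qquad
|u_N'|+|u_N|\lesssim\|f_N\|.
\end{equation}
For $k>N$ put $\ka_k=\sqrt{-z_k}$. For $x\le0$,
\begin{equation}\label{eq:closed}
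u_k=\frac{d_ke^{\ka_kx}-e^{-\ka_k|\cdot|}*f_k}{2\ka_k},\qquad
d_k=\int_0^Be^{-\ka_kx}G\sin(k\ph)\,dx .
\end{equation}
Here $d_k=\cS(\ka_k)+O(e^{-\ka_kB/4}V^{1/2})$. Using the first bound of
\eqref{eq:S} for $k\le2N$ and the second for $k>2N$, we obtain
\begin{equation}\label{eq:dk}
|d_k|+|u_k'(0)|+\omega_k|u_k(0)|\lesssim\sqrt N\omega_k^{-1}\cA^{1/2}
\qquad(k>N).
\end{equation}

Suppose that $\eta\in\NN+\frac12$ and $N<\eta<2N$. Then
$e^{-\ka x}\cos(\eta s)$ solves the Helmholtz equation and vanishes on $y=0$.
Green's formula on $W$ gives
\[
\int_0^Be^{-\ka x}\cos(\eta\ph)G\,dx
=-\frac2\pi\sum_k\frac{k\,(u_k'(0)+\ka u_k(0))}{\ka^2+z_k}.
\]
By \eqref{eq:open} and the Cauchy--Schwarz inequality, the terms $k<N$
contribute at most a constant times
\begin{equation}\label{eq:opensum}
\sum_{k<N}\frac{N\|f_k\|}{\omega_k(\ka+\omega_k)}
\lesssim\Bigl(\sum_{j\ge1}\frac{\sqrt N\cF}{\sqrt j\,(K+\sqrt j)^2}\Bigr)^{1/2}
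\lesssim K^{-1/2}\cA^{1/2}.
\end{equation}
The term containing $u_N'(0)$ is $O(K^{-2}\cA^{1/2})$. Let
$j_0=\eta-N\asymp K^2$. Since $\ka^2+z_k=\eta^2-k^2$, \eqref{eq:dk} bounds
the terms $k=N+j$ by a constant times
\[
\cA^{1/2}\sum_{j\ge1}\frac{j^{-1/2}+K/j}{|j-j_0|}
\lesssim\frac{\log(2+K)}K\cA^{1/2}.
\]
Thus
\begin{equation}\label{eq:C}
\cC(\ka)=-\frac2\pi\frac{N\ka}{\ka^2+z_N}u_N(0)+O(K^{-1/2}\cA^{1/2}).
\end{equation}

Take $\eta=N+i-\frac12$ for $i=1,2,3$. The corresponding values of $\ka$ are
$\nu_i\sim\sqrt{(2i-1)N}$. The numbers
$c_i=N/\prod_{i'\ne i}(\nu_i-\nu_{i'})$ are bounded and satisfy
\[
\sum c_i=\sum c_i\nu_i=0,\qquad
\sum\frac{c_i}{\nu_i}=\frac N{\nu_1\nu_2\nu_3}\asymp N^{-1/2}.
\]
By the first two relations, \eqref{eq:dual} applies to $\sum c_i\cC(\nu_i)$
with $D\asymp N$ and $\ka=\nu_1$. So this sum is $O(\cM^{1/2})$. By the third
relation and \eqref{eq:C}, $\sqrt N|u_N(0)|\lesssim\cA^{1/2}$. Inserting this
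in \eqref{eq:C} gives the bound on $\cC(\sigma)$.

Finally, for $x<0$ we have $G=-\frac2\pi\sum ku_k$, with convergence in $L^2$
because $u\in H^2$. For $k\le N$,
\[
(\ka^2+z_k)\int_{-\infty}^0e^{\ka x}u_k
=\ka u_k(0)-u_k'(0)+\int e^{\ka x}f_k .
\]
These modes contribute $O(K^{-1/2}\cA^{1/2})$ to $\cR(\ka)$, by
\eqref{eq:opensum} and the bounds on $u_N(0)$ and $u_N'(0)$. By \eqref{eq:dk},
the terms $d_k$ of \eqref{eq:closed} contribute at most a constant times
\[
\cA^{1/2}\sum_{j\ge1}\frac1{j(K+\sqrt j)}\lesssim K^{-1/2}\cA^{1/2}.
\]
As $f$ is supported in $x\le-a$, the terms $f_k$ of \eqref{eq:closed}
contribute
$O(N^{-\infty})\sum_{k>N}\|f_k\|/(\ka+\ka_k)=O(N^{-\infty})(V/\ka)^{1/2}$.
\end{proof}

\subsubsection{A quadratic form on the boundary}
Write $r=x-x'$ and $d=\ph(x)-\ph(x')$, and consider the absolutely convergent
integral
\[
Q=\int_\sigma^\infty\iint_{x'<x}\tG(x)\tG(x')\,e^{-\ka r}\,
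\frac{\sin(\eta d)}\eta\,dx'\,dx\,d\ka .
\]
Only $0<x<B/2$ contributes.

\begin{lem}\label{lem:Qup}
We have $|Q|\lesssim\cF$.
\end{lem}

\begin{proof}
Let $U=\chi(x/B)u$. Then $(\Delta+E)U=\tilde f=f+f^\sharp$, where $f^\sharp$
is supported in $B/4\le x\le B/2$ and $\|f^\sharp\|^2\lesssim V$ by
\eqref{eq:up1}. Extend $U$ by zero to the plane and put $U^r(x,y)=U(x-r,y)$.
Translations to the left map $\Omega_\infty$ into itself, so
$U^r\in H^2(\Omega_\infty)$ for $r>0$. Green's formula for $U$ and $U^r$
gives
\[
\int\tG(x)U(x-r,L(x))\,dx=\langle\tilde f,U^r-U^{-r}\rangle .
\]
Integrating against $e^{-\sigma r}/r=\int_\sigma^\infty e^{-\ka r}d\ka$, we
get
\begin{equation}\label{eq:transl}
\int_\sigma^\infty\!\!\int\tG(x)\int_0^\infty e^{-\ka r}U(x-r,L(x))
\,dr\,dx\,d\ka=\langle\tilde f,\cH U\rangle .
\end{equation}
Here $\cH$ is convolution in $x$ with the principal value of
$e^{-\sigma|r|}/r$, that is, the Fourier multiplier $-2i\arctan(\xi/\sigma)$.

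Fix $0<x<B/2$. The cap $Z_x=\Omega_\infty\cap\{y>L(x)\}$ lies in $\{x'<x\}$.
Apply Green's formula on $Z_x$ to $U$ and the Helmholtz solution
\[
w(x',y)=e^{-\ka(x-x')}\eta^{-1}\sin\bigl(\eta(y-L(x))\bigr).
\]
It gives
\[
\int_0^\infty e^{-\ka r}U(x-r,L(x))\,dr
=-\int_{-\infty}^x\tG(x')e^{-\ka r}\frac{\sin(\eta d)}\eta\,dx'
+\int_{Z_x}\tilde fw .
\]
So the left side of \eqref{eq:transl} is $-Q$ plus an error. We have
$\int_\sigma^\infty|w|\,d\ka\le e^{-\sigma r}/(\la r)$, and $Z_x$ has height
$O(r)$ at $x'$. Hence the error is at most a constant times
\[
\la^{-1}\iint_{x'<x,\ x>0}|\tG(x)|\,r^{-1/2}e^{-\sigma r}
\|\tilde f(x',\cdot)\|\,dx'\,dx .
\]
For $f$ we have $r\ge a$, and for $f^\sharp$ we have $x\ge B/4$. By
\eqref{eq:apriori} the error is $O(V/N)=O(\cF)$.

It remains to bound $\langle\tilde f,\cH U\rangle$. The operator $\cH$ is
bounded, and its kernel is exponentially small at a fixed distance from the
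diagonal. By \eqref{eq:up1}, $u$ has norm $O(V^{1/2}/N)$ on $\{x>B/8\}$.
Hence $\langle f^\sharp,\cH U\rangle=O(V/N)$.

In $\langle f,\cH U\rangle$ we may replace $U$ by $\chi_1(x)u$, up to
$O(N^{-\infty})V$, where $\chi_1=1$ for $x\le-a/2$ and $\chi_1=0$ for
$x\ge-a/4$. For $k\le N$, \eqref{eq:open} gives
$\|\cH(\chi_1u_k)\|\lesssim\|f_k\|/\omega_k$. When $k=N$ this uses
$|\arctan(\xi/\sigma)|\le|\xi|/\sigma$. For $k>N$, \eqref{eq:closed} and
\eqref{eq:S} give
$\|\chi_1u_k\|\lesssim\|f_k\|/N+e^{-\ka_ka/4}V^{1/2}$. Summing over $k$, we
obtain $\langle f,\cH U\rangle=O(\cF)$.
\end{proof}

\begin{lem}\label{lem:Qlow}
We have $\sigma Q=\cM+O(M^{-1/2}\cA+\sigma\cF)$.
\end{lem}

\begin{proof}
The region $x'<0$ contributes
$\int_\sigma^\infty\eta^{-1}\cS(\ka)\cR(\ka)\,d\ka$ to $Q$. By \eqref{eq:S}
and Lemma \ref{lem:junction}, this is $O(\sigma^{-1}M^{-1/2}\cA)$.

In the region $x'>0$ we replace $\eta$ by $\la$. We have
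\[
\Bigl|\frac{\sin(\eta d)}\eta-\frac{\sin(\la d)}\la\Bigr|
\lesssim d\min\Bigl(1,\frac{\ka^2}E\Bigr),\qquad
\frac dr\lesssim x\le\sqrt{xx'}+r .
\]
After integration in $\ka$, the error has kernel
$O\bigl((\sqrt{xx'}+r)\min(1,(\la r)^{-2})\bigr)$. By Young's inequality and
\eqref{eq:apriori}, it contributes $O(V/N)$. The remaining kernel is
\[
e^{-\sigma r}\frac{\sin(\la d)}{\la r}
=e^{-\sigma r}\Bigl(\frac{q(x)+q(x')}2+O(r^2)\Bigr)
\frac12\int_{-1}^1e^{i\tau\la d}\,d\tau .
\]
The term $O(r^2)$ contributes $O(\sigma^{-3}N^{1/2}V)=O(\cF)$. By symmetry in
$(x,x')$, the main term contributes the mean over $\tau$ of
$\sigma^{-1}\re\int_0^\infty qg_\tau\overline{F_\tau}$. Two integrations by
parts, using $q(0)=0$, give
\begin{align*}
\re\int_0^\infty qg_\tau\overline{F_\tau}
={}&\int_0^\infty q\bigl(|F_\tau|^2+\sigma^{-2}|F_\tau'|^2\bigr)\\
&-\frac1{2\sigma^2}\Bigl(q'(0)|F_\tau(0)|^2+\int_0^\infty q''|F_\tau|^2\Bigr).
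\end{align*}
We have $\sigma^{-2}\|F_\tau\|^2\lesssim\sigma^{-2}N^{1/2}V\le\sigma\cF$.
Finally, \eqref{eq:dual} with $D\asymp N$ and $\ka=\sigma$ gives
\[
\frac2\sigma F_\tau(0)=\int_0^\infty e^{-\sigma x+i\tau\la\ph}\tG\,dx
=\cC(\sigma)+O(M^{-2}\cM^{1/2}).
\]
So $\sigma^{-2}|F_\tau(0)|^2\lesssim M^{-1}\cA$ by Lemma \ref{lem:junction}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Lemmas \ref{lem:Qup} and \ref{lem:Qlow} give
$\cA\lesssim M^{-1/2}\cA+M\sqrt N\cF$. Fixing $M_0$ large, we get
$\cA\lesssim\sqrt N\cF$. We conclude with Lemma \ref{lem:junction}.
\end{proof}

\subsection{Averaging over $t$}
Fix $E$ satisfying \eqref{eq:range} and an interval $I\subset J$ of length at
most $N^{-1/2}$. Consider the $O(N^2)$ indices $n$ such that $E_n(t_n)=E$ for
some, necessarily unique, $t_n\in I$. Put
\[
v^n=|E_n'(t_n)|^{-1/2}\,u^n(t_n).
\]
Let $\Pi u=\frac2\pi1_R\,u_N(x)\sin(Ns)$. This is the orthogonal projection
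onto the $N$th vertical mode in $R$.

\begin{prop}\label{prop:avg}
Uniformly in $E$ and $I$,
\[
\sum_nv^n_N(0)^2\lesssim N^{-1},\qquad
\sum_n\|v^n-\Pi v^n\|^2\lesssim N^{-1/2}\log^2N .
\]
\end{prop}

\begin{proof}
Let $\mu_k=\sqrt{z_k}$, which is real or imaginary. On $[-t_n,0]$ we have
$v_k^n=c_k^n\mu_k^{-1}\sin(\mu_k(x+t_n))$ with $c_k^n$ real. With
$\sinc\xi=\xi^{-1}\sin\xi$, we claim that
\begin{equation}\label{eq:orth}
\sum_kc_k^nc_k^{n'}\sinc\bigl(\mu_k(t_n-t_{n'})\bigr)=\frac\pi2\delta_{nn'} .
\end{equation}
If $t_n=t_{n'}$, this is \eqref{eq:had}. Otherwise, Green's formula on $W$
shows that the Wronskians of $v_k^n$ and $v_k^{n'}$ at $0$ sum to zero.
Dividing by $t_n-t_{n'}$ gives \eqref{eq:orth}.

By \eqref{eq:had} and \eqref{eq:up1}, $\|v^n\|\lesssim1$. Hence
$|c_k^n|\lesssim\ka_k^{3/2}e^{-\ka_kt_n}$ for $k>N$, and these modes
contribute $O(N^{-\infty})$ to \eqref{eq:orth}. Let $P_k$ be the Hermitian
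form whose matrix is the $k$th term of \eqref{eq:orth}. Then
$\sum_{k\le N}P_k(\alpha)\le2|\alpha|^2$ for every vector $\alpha$. For
$k<N$,
\[
P_k(\alpha)=\frac1{2\mu_k}\int_{-\mu_k}^{\mu_k}
\Bigl|\sum_n\alpha_nc_k^ne^{i\xi t_n}\Bigr|^2d\xi\ge0 .
\]
For $k=N$ the sinc factors lie in $[\frac12,2]$. Taking $\alpha_n=c_N^n$
gives $\sum_n(c_N^n)^2\le4$. It follows that $|P_N(\alpha)|\le8|\alpha|^2$
and $\sum_{k<N}P_k(\alpha)\le10|\alpha|^2$ for every $\alpha$.

Let $\alpha$ be a real unit vector and let $t_*$ be the midpoint of $I$.
Define $\beta_n$ by
\[
\alpha_n=\beta_n\,N^{-1/2}\int_{-\sqrt N}^0e^{i\xi(t_n-t_*)}d\xi,
\]
so that $|\beta_n|\le2|\alpha_n|$. For $k<N$, the number
$A_k=\sum_n\alpha_nc_k^ne^{i\mu_k(t_n-t_*)}$ is the mean of
$\sum_n\beta_nc_k^ne^{i\xi(t_n-t_*)}$ over $[\mu_k-\sqrt N,\mu_k]$. Therefore
\[
\sum_{k<N}\frac{|A_k|^2}{\mu_k}\le2N^{-1/2}\sum_{k<N}P_k(\beta)
\lesssim N^{-1/2}.
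\]

Let $u=\chi_2(x)\sum_n\alpha_nv^n$, where $\chi_2=0$ for $x\le-3a/2$ and
$\chi_2=1$ for $x\ge-a$. Let $f=(\Delta+E)u$. Then $\|f_k\|\lesssim|A_k|$ for
$k<N$ and $\|f_N\|\lesssim\sum_n|\alpha_nc_N^n|\lesssim1$. The modes $k>N$ of
$f$ have total norm $O(N^{-\infty})$. Hence
\begin{equation}\label{eq:FV}
\cF\lesssim N^{-1/2},\qquad V\lesssim N^{1/2}.
\end{equation}
Proposition \ref{prop:trace} gives
$(\sum_n\alpha_nv_N^n(0))^2\lesssim N^{-1}$. Taking the supremum over
$\alpha$ proves the first estimate.

For $k\ne N$, \eqref{eq:ode}, \eqref{eq:apriori} and
$|\sin(k\ph)|\lesssim\min(1,kx^2)$ give
\[
\sup u_k^2\le|z_k|^{-1}\|h_k\|_{L^1}^2\lesssim|z_k|^{-1}\log(2+k)\,V .
\]
By \eqref{eq:up2}, $u_N(x)^2\lesssim V/N$ for $x\ge0$. We use \eqref{eq:FV}
and take the supremum over $\alpha$ for each $k$ and $x$ separately:
\begin{align*}
\sum_nv_k^n(x)^2&\lesssim N^{1/2}|z_k|^{-1}\log(2+k)&&(k\ne N,\ x\ge-a),\\
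\sum_nv_N^n(x)^2&\lesssim N^{-1/2}&&(x\ge0).
\end{align*}
For $k\ne N$, the explicit form of $v_k^n$ shows that its norm on $(-t_n,0)$
is controlled by its norm on $(-a,0)$. Since
$\sum_{k\ne N}|z_k|^{-1}\log(2+k)\lesssim N^{-1}\log^2N$, Parseval's formula
gives the second estimate.
\end{proof}

\subsection{Existence of bouncing ball modes}
The normalized modes of $R$, extended by zero, and their energies are
\[
\phi_{N,\ell}=\frac2{\sqrt{\pi t}}\,1_R\sin\frac{\ell\pi x}t\,\sin(Ny),
\qquad E_{N,\ell}(t)=N^2+\frac{\ell^2\pi^2}{t^2}.
\]

\begin{thm}\label{thm:bb}
Let $L$ be concave and smooth on $[0,B)$, and assume \eqref{eq:stad}. For
every compact interval $J\subset(0,\infty)$ there is $C$ with the following
property. Let $N$ be large, and let $\ell\in\NN$ and $A\ge1$ be at most
$N^{1/4}$. Then, for $t\in J$ outside a set of measure at most $C/A$, one of
the eigenfunctions $u=\pm u^n(t)$ satisfies
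\[
|E_n(t)-E_{N,\ell}(t)|\le A\ell^2N^{-1/2},\qquad
\|u-\phi_{N,\ell}\|\le CA\ell N^{-1/4}\log N .
\]
\end{thm}

\begin{proof}
Write $\phi=\phi_{N,\ell}$ and $E_*=E_{N,\ell}$. For small $h$, the function
$\phi^h=(1-\chi(-x/h))\phi$ satisfies
\[
\|\phi-\phi^h\|^2\lesssim\ell^2h^3,\qquad
\|(\Delta+E_*)\phi^h\|^2\lesssim\ell^2/h .
\]
Taking for $h$ a small multiple of $\ell^{-2/3}$, we find $C_1$ such that,
for all $t\in J$,
\begin{equation}\label{eq:half}
\sum_{|E_n-E_*|\le C_1\ell^{4/3}}\langle u^n,\phi\rangle^2\ge\frac12 .
\end{equation}
Green's formula on $R$ gives
\begin{equation}\label{eq:overlap}
|E_n-E_*|\,|\langle u^n,\phi\rangle|\lesssim\ell\,|u_N^n(0)| .
\end{equation}

Let $\ell^2N^{-1/2}\le\delta\le2C_1\ell^{4/3}$. We claim that
\begin{align}
\int_J\sum_{|E_n-E_*|\le\delta}u_N^n(0)^2\,dt&\lesssim\delta N^{-1/2},
\label{eq:avg1}\\
\int_J\sum_{|E_n-E_*|\le\delta}\|u^n-\Pi u^n\|^2\,dt&\lesssim\delta\log^2N .
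\label{eq:avg2}
\end{align}
On each branch we change variables from $t$ to $E=E_n(t)$. The Jacobian turns
$u^n$ into $v^n$. The energy $E$ ranges over an interval of length
$O(\ell^2)$, on which \eqref{eq:range} holds for a suitable $C_0$. For fixed
$E$, the condition $|E-E_*(t_n)|\le\delta$ confines $t_n$ to an interval of
length $O(\delta/\ell^2)$. This is covered by $O(\delta\sqrt N/\ell^2)$
intervals of length $N^{-1/2}$. Proposition \ref{prop:avg} then gives both
bounds.

Put $\delta_0=A\ell^2N^{-1/2}$, which is $o(\ell^{4/3})$. If no eigenvalue of
$\Omega_t$ lies within $\delta_0$ of $E_*$, then \eqref{eq:half} and
\eqref{eq:overlap} give
\[
1\lesssim\sum_{\substack{\delta=2^j\delta_0\le2C_1\ell^{4/3}\\ j\ge1}}
\frac{\ell^2}{\delta^2}\sum_{|E_n-E_*|\le\delta}u_N^n(0)^2 .
\]
By \eqref{eq:avg1}, the right side has integral $O(1/A)$ over $J$. So these
values of $t$ form a set of measure $O(1/A)$. By \eqref{eq:avg2}, outside
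another set of measure $O(1/A)$, every $u^n$ with $|E_n-E_*|\le\delta_0$
satisfies
\[
\|u^n-\Pi u^n\|^2\le A\delta_0\log^2N=(A\ell N^{-1/4}\log N)^2 .
\]
Finally, $\Pi u^n$ is a multiple of $1_R\sin(\mu(x+t))\sin(Ny)$ with
$|\mu-\ell\pi/t|\lesssim A\ell N^{-1/2}$. As $u^n$ and $\phi$ are unit
vectors, the theorem follows.
\end{proof}

\begin{cor}
Theorem \ref{thm:intro}(2) holds.
\end{cor}

\begin{proof}
Take the quarter stadium, $\ell=1$ and $A$ fixed. By Fatou's lemma, the set
of $t\in J$ that are exceptional for all large $N$ has measure at most $C/A$.
Let $A\to\infty$ and exhaust $(0,\infty)$ by intervals $J$. Odd reflections
extend the eigenfunctions to the full stadium.
\end{proof}

\begin{rem}
These eigenvalues lie within $O(E^{-1/4})$ of the spectrum of the rectangle.
So almost every stadium has infinitely many eigenvalues that violate the
non-resonance condition of \cite{HM} for each $\eps<\frac14$. Theorem
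\ref{thm:intro}(1) covers them as well.
\end{rem}

\begin{rem}
Take $A=\log^2N$ and $\ell\le N^{1/4}\log^{-4}N$. Among the pairs $(N,\ell)$
with $2^j\le N<2^{j+1}$, the exceptional proportion has integral $O(j^{-2})$
over $J$, so it tends to $0$ for almost every $t$. Hence almost every stadium
has at least $cE^{5/8}\log^{-4}E$ orthonormal eigenfunctions below energy $E$
that are within $O(1/\log E)$ of modes of the rectangle. The width
$\ell^2N^{-1/2}$ and the exponent $\frac58$ appear heuristically in
\cite{LBK} for another billiard. For the stadium, \cite{BSS,LBK} predict a
count of order $E^{3/4}$, which we neither prove nor exclude.
\end{rem}

\appendix
\section{One-dimensional control estimates}

The following elementary estimates are $L^1$ counterparts of those in
\cite{BZ} and \cite[Appendix]{HM}.

\begin{lem}\label{lem:1d}
Let $0<b\le1$ and $v\in W^{2,1}(-t,b)$, with $v(-t)=0$ or $v'(-t)=0$. Let
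$z\in\RR$ and $h=v''+zv$. The following hold, with constants depending only
on $t$.
\begin{enumerate}
\item $|v(0)|+b|v'(0)|\lesssim b^{-1/2}\|v\|_{L^2(0,b)}+b\|v''\|_{L^1(0,b)}$.
\item If $|z|\ge\frac14b^{-2}$, then
\[
\sup_{[-t,0]}|v|\lesssim b^{-1/2}\|v\|_{L^2(0,b)}
+|z|^{-1/2}\|h\|_{L^1(-t,b)} .
\]
\item $\sup_{[-t,0]}|v|\lesssim|v(0)|+|v'(0)|+\|h\|_{L^1(-t,0)}$.
\item If $z\le-1$, then $|v'(0)|\lesssim|z|^{1/2}|v(0)|+\|h\|_{L^1(-t,0)}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $(0,b)$, $v$ differs from $v(0)+xv'(0)$ by at most $b\|v''\|_{L^1(0,b)}$.
The $L^2(0,b)$ norm of this affine function is comparable to
$b^{1/2}(|v(0)|+b|v'(0)|)$. This proves (1).

If $z=\mu^2>0$, then
\[
v(x)=v(0)\cos(\mu x)+v'(0)\frac{\sin(\mu x)}\mu
+\int_0^x\frac{\sin(\mu(x-x'))}\mu h(x')\,dx' .
\]
This gives (3). It also gives (2), because for $\mu b\ge\frac12$ the
amplitude of a sinusoid of frequency $\mu$ is at most $Cb^{-1/2}$ times its
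$L^2(0,b)$ norm.

If $z=-\ka^2<0$, let $Y(x)$ be $\sinh(\ka(x+t))$ or $\cosh(\ka(x+t))$,
according to the condition at $-t$. For $x_1\in[0,b]$ and $x\le x_1$,
\begin{gather*}
v(x)=v(x_1)\frac{Y(x)}{Y(x_1)}-\int_{-t}^{x_1}\Gamma(x,x')h(x')\,dx',\\
\Gamma(x,x')=\frac{Y(\min(x,x'))\,\sinh\bigl(\ka(x_1-\max(x,x'))\bigr)}
{\ka Y(x_1)} .
\end{gather*}
Since $Y$ increases and $Y(x_1)\ge Y(x)\cosh(\ka(x_1-x))$, we have
$0\le\Gamma\le\min(\ka^{-1},t+1)$. Choosing $x_1$ with
$|v(x_1)|\le b^{-1/2}\|v\|_{L^2(0,b)}$ gives (2). Choosing $x_1=0$ gives (3),
and differentiating at $x=0$ then gives (4). The case $z=0$ of (3) follows
from Taylor's formula.
\end{proof}

\end{document}
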